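\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{propA}{Proposition A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\parag}{\par\medskip\refstepcounter{theorem}\noindent\thetheorem.\quad}

\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\KK}{\mathbb K}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spec}{Spec}

\title{The second coefficient in the Riemann--Roch problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the dimensions of the linear systems $|mL|$ for a big divisor $L$ on a
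normal projective variety of dimension $n$, in arbitrary characteristic. We prove
that $h^0(mL)=\alpha m^n+\beta m^{n-1}+O(m^{n-2})$, compute $\beta$ from the
canonical class, and show that a third coefficient need not exist. As a
consequence, the log discrepancy of any divisorial valuation centred at a closed
point can be read off from its Hilbert function.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a normal projective variety of dimension $n\ge2$ over an algebraically
closed field, and let $L$ be a divisor on $X$. The Riemann--Roch problem asks how
$h^0(X,mL)$ behaves for large $m$. For an ample Cartier divisor the answer is a
polynomial, which begins with
\begin{equation}\label{classical}
\frac{L^n}{n!}\,m^n-\frac{L^{n-1}\cdot K_X}{2(n-1)!}\,m^{n-1}.
\end{equation}
If $L$ is only big, its section ring need not be finitely generated, and the
Riemann--Roch theorem no longer controls $h^0(X,mL)$.

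For surfaces, Zariski \cite{Za} showed that $h^0(X,mL)$ differs from a quadratic
polynomial by a bounded function. Cutkosky and Srinivas \cite{CS} proved that this
function is eventually periodic in characteristic zero. In higher dimension,
\eqref{classical} is known to be correct up to $O(m^{n-2})$ for nef and big divisors
in characteristic zero (see \cite{KM}, \cite{Ma}). The general case cannot be reduced
to this one, because Zariski decompositions need not exist.

For an arbitrary big divisor one has $h^0(X,mL)=\vol(L)m^n/n!+o(m^n)$, where the
volume $\vol(L)$ may be irrational (see \cite{FT}, \cite{LM}, \cite{KK}, \cite{Cu}).
Chen \cite{Ch} bounded the remainder from above by $O(m^{n-1})$. Boucksom, Favre and
Jonsson \cite{BFJ} showed that the volume is differentiable, with derivative given by
the positive intersection product $\langle L^{n-1}\rangle$. The number
$\langle L^{n-1}\rangle\cdot K_X$ was studied by Li \cite{Li}, in connection with
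K-stability, as a substitute for the second coefficient of \eqref{classical}. As far
as we know, it has remained open for $n\ge3$ whether $h^0(X,mL)$ has a second
coefficient at all.

We prove that it always does. This is Theorem \ref{main} of \S2, which applies to Weil
divisors and reflexive sheaves in every characteristic. For a big divisor on a smooth
complex variety it reads
\begin{equation}\label{smooth}
h^0(X,mL)=\frac{\vol(L)}{n!}\,m^n-\frac{\langle L^{n-1}\rangle\cdot K_X}{2(n-1)!}\,m^{n-1}
+O(m^{n-2}).
\end{equation}
The error term is optimal in every dimension (Remark \ref{sharp}).

In \S3 we deduce two-term expansions for the colengths of divisorial valuation ideals,
and for the mean order of vanishing along a divisor over a Fano manifold. No finite
generation is assumed.

The method is modelled on Hilbert--Kunz theory. Huneke, McDermott and Monsky
\cite{HMM} obtained a second coefficient for the Hilbert--Kunz function of a normal
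ring by comparing Frobenius direct images with free modules, and Kurano \cite{Ku}
related that coefficient to the canonical class. We make such a comparison for global
sections, with constants that do not depend on the characteristic. Reduction modulo
many primes was used earlier to control the cohomology of multiples of a line bundle
by Totaro \cite{To}, following Arapura.

\section{Preliminaries}

\parag Throughout, $k$ is an algebraically closed field and $X$ is a normal projective
variety over $k$ of dimension $n\ge2$, with function field $\KK$. Divisors are Weil
divisors. The local ring of a prime divisor $D$ is denoted by $\cO_{X,D}$, and the
coefficient of $D$ in a divisor $M$ by $\ord_DM$. We regard $H^0(M)$ as the space of
$f\in\KK$ with $\dv f+M\ge0$. Put
$$
w_D(M)=h^0(M)-h^0(M-D).
$$
This number depends only on the linear equivalence class of $M$. If $\ord_DM=0$, it is
the dimension of the image of $H^0(M)$ in $k(D)$.

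Write $M\le_DM'$ if $M'-M$ is linearly equivalent to an effective divisor that does not
contain $D$. Multiplication by the corresponding section shows that
\begin{equation}\label{mono}
M\le_DM'\quad\Longrightarrow\quad w_D(M)\le w_D(M').
\end{equation}

A divisor $L$ is {\sf big} if $m_0L\sim A+B$ for some $m_0>0$, some ample Cartier
divisor $A$ and some effective divisor $B$. Given a big divisor, we fix such a
decomposition and call a prime divisor {\sf good} if it is not a component of $B$.

\begin{lemma}\label{good}
Let $L$ be big, $D$ a good prime divisor and $G$ any divisor. Then $0\le_DmL+G$ for all
$m\gg0$.
\end{lemma}

\begin{proof}
Write $m=jm_0+i$ with $0\le i<m_0$. Then $mL+G\sim(iL+G+jA)+jB$, and the sheaf
$\cO_X(iL+G+jA)$ is globally generated for $j\gg0$.
\end{proof}

We shall use the following result of the theory of Newton--Okounkov bodies.

\begin{theorem}[{\cite{KK}; see also \cite{LM}, \cite{Cu}}]\label{okounkov}
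Let $Y$ be an integral projective variety of dimension $d$ over $k$, and $\mathcal N$ a
line bundle on $Y$. Let $W_m\subset H^0(Y,\mathcal N^m)$ be subspaces with
$W_mW_l\subset W_{m+l}$ and $W_m\ne0$ for $m\gg0$. Then $\dim W_m/m^d$ has a finite
limit.
\end{theorem}

Suppose that $L$ is a divisor and $D$ is a prime divisor with $0\le_DmL$ for all
$m\gg0$. Then the limits
\begin{equation}\label{limits}
\alpha=\lim_{m\to\infty}\frac{h^0(mL)}{m^n},\qquad
\nu_D=\lim_{m\to\infty}\frac{w_D(mL)}{m^{n-1}}
\end{equation}
exist. Indeed, we may assume that $\ord_DL=0$. Since $L\le_DH$ for a sufficiently ample
$H$, there is a Cartier divisor $N\ge L$ with $\ord_DN=0$. Theorem \ref{okounkov}
applies to the subspaces $H^0(mL)\subset H^0(mN)$ and to their restrictions to $D$. The
number $n!\,\alpha$ is the volume $\vol(L)$, and $(n-1)!\,\nu_D$ is the restricted volume
$\vol_{X|D}(L)$ of \cite{ELMNP}.

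\parag A {\sf lattice} $V$ of rank $r$ is a collection of free $\cO_{X,D}$-submodules
$V_D\subset\KK^r$ of rank $r$, one for each prime divisor $D$, such that
$V_D=\cO_{X,D}^r$ for almost all $D$. Lattices are the same as reflexive sheaves with a
basis of the generic fibre. Inclusions, sums and intersections are taken at each $D$
separately. We put
$$
H^0(V)=\bigcap_DV_D,\qquad V(M)_D=t_D^{-\ord_DM}V_D,
$$
where $t_D$ is a uniformizer of $\cO_{X,D}$. The divisor $c_1(V)$ is defined by
$$
\ord_Dc_1(V)=-\ord_D\det(v_1,\dots,v_r),
$$
where $v_1,\dots,v_r$ is a basis of $V_D$. If $V'\subset V$, the coefficient of $D$ in
$c_1(V)-c_1(V')$ is the length of $V_D/V'_D$.

Let $\Gamma$ be an effective divisor. Denote by $\Sigma$ the set of its components and by
$\gamma$ the sum of its coefficients. For each $D\in\Sigma$ let $P_D$ be an effective
divisor that does not contain $D$. Let $\cG_D$ be the finite set of divisors $G$ with
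$$
-2\Gamma-P_D\le G\le\Gamma .
$$

\begin{definition}
A lattice $V$ of rank $r$ is {\sf bounded by} $(\Gamma,P)$ if

a) $\cO(-\Gamma)^r\subset V\subset\cO(\Gamma)^r$;

b) for every $D\in\Sigma$ the module $V_D$ is generated by $H^0(V(P_D))$.
\end{definition}

The point of the next estimate is that the error is linear in the rank.

\begin{proposition}\label{compare}
Let $M$ be a divisor, and let $u_D$ $(D\in\Sigma)$ and $\varepsilon$ be real numbers such
that
$$
|w_D(M+G)-u_D|\le\varepsilon\qquad\text{for all } D\in\Sigma,\ G\in\cG_D .
$$
Then every lattice $V$ of rank $r$ bounded by $(\Gamma,P)$ satisfies
$$
\Bigl|\,h^0(V(M))-r\,h^0(M)-\sum_{D\in\Sigma}u_D\ord_Dc_1(V)\Bigr|\le3r\gamma\varepsilon .
$$
\end{proposition}

\begin{proof}
Choose divisors $-\Gamma=\Gamma_0<\Gamma_1<\dots<\Gamma_{2\gamma}=\Gamma$ such that each
difference $D_i=\Gamma_i-\Gamma_{i-1}$ is prime and $\Gamma_\gamma=0$. The length of
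$V_D/\cO(-\Gamma)^r_D$ is
$$
\ell_D=\ord_Dc_1(V)+r\ord_D\Gamma ,
$$
and $\sum_D\ell_D\le2r\gamma$ by a). We estimate
$$
\delta=h^0(V(M))-r\,h^0(M-\Gamma)
$$
from both sides, using two filtrations that lead from $\cO(-\Gamma)^r$ to $V$.

\smallskip
\noindent{\it Upper bound.} Put $V_i=V\cap\cO(\Gamma_i)^r$. Fix $i$ and write $D=D_i$. The
quotient
$$
\Phi=\cO(M+\Gamma_i)_D/\cO(M+\Gamma_{i-1})_D
$$
is a line over $k(D)$. The image $W\subset\Phi$ of $H^0(M+\Gamma_i)$ has dimension
$w_D(M+\Gamma_i)$ over $k$. The quotient $T=V_i(M)_D/V_{i-1}(M)_D$ is a $k(D)$-subspace of
$\Phi^r$; let $s_i$ be its dimension.

The map $H^0(V_i(M))\to\Phi^r$ has kernel $H^0(V_{i-1}(M))$, and its image lies in
$T\cap W^r$. The projection of $\Phi^r$ onto a suitable set of $s_i$ coordinates is
injective on $T$, so it embeds $T\cap W^r$ in $W^{s_i}$. Therefore
$$
h^0(V_i(M))-h^0(V_{i-1}(M))\le s_i\,w_D(M+\Gamma_i)\le s_i(u_D+\varepsilon).
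$$
The sum of the $s_i$ over all $i$ with $D_i=D$ is $\ell_D$. Hence
$\delta\le\sum_D\ell_D(u_D+\varepsilon)$.

\smallskip
\noindent{\it Lower bound.} Put $V^i=\cO(-\Gamma)^r+V(\Gamma_i-\Gamma)$. By a), we have
$V^0=\cO(-\Gamma)^r$ and $V^{2\gamma}=V$. Fix $i$ and write
$$
D=D_i,\qquad M'=M+\Gamma_i-\Gamma,\qquad \Phi'=\cO(M')_D/\cO(M'-D)_D .
$$
The module $T'=V^i(M)_D/V^{i-1}(M)_D$ is a quotient of
$V(M')_D/V(M'-D)_D=\Phi'\otimes V_D$. Let $s'_i$ be its dimension over $k(D)$. By b) there
are $v_1,\dots,v_{s'_i}\in H^0(V(P_D))$ such that $(\varphi_j)\mapsto\sum\varphi_jv_j$ is an
isomorphism from $(\Phi')^{s'_i}$ onto $T'$.

If $f_j\in H^0(M'-P_D)$, then $\sum f_jv_j$ belongs to $H^0(V(M'))\subset H^0(V^i(M))$. Since
$P_D$ does not contain $D$, the image of $H^0(M'-P_D)$ in $\Phi'$ has dimension
$w_D(M'-P_D)$. As $\Gamma_i-\Gamma-P_D\in\cG_D$, we obtain
$$
h^0(V^i(M))-h^0(V^{i-1}(M))\ge s'_i\,w_D(M'-P_D)\ge s'_i(u_D-\varepsilon).
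$$
Again the $s'_i$ with $D_i=D$ add up to $\ell_D$. Hence
$\delta\ge\sum_D\ell_D(u_D-\varepsilon)$.

\smallskip
We have shown that $|\delta-\sum_D\ell_Du_D|\le2r\gamma\varepsilon$. Moreover,
$$
h^0(M)-h^0(M-\Gamma)=\sum_{i=1}^{\gamma}w_{D_i}(M+\Gamma_i)
$$
differs from $\sum_Du_D\ord_D\Gamma$ by at most $\gamma\varepsilon$. Subtracting $r$ times
this quantity from $\delta$ gives the result.
\end{proof}

\parag\label{coordinates} A {\sf coordinate system} is a tuple $x=(x_1,\dots,x_n)\in\KK^n$
with $dx=dx_1\wedge\dots\wedge dx_n\ne0$. Let $K_x$ be the divisor of the form $dx$; it is a
canonical divisor. Let $Q_x$ be the sum of the polar divisors of $x_1,\dots,x_n$, and put
$$
\Gamma_x=Q_x+\sum_D|\ord_DK_x|\,D .
$$
We say that $x$ is {\sf adapted} to a prime divisor $D$ if $\Gamma_x$ does not contain $D$
and $\ord_Dx_n=1$. In this case $x_1,\dots,x_{n-1}$ restrict to a coordinate system of the
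field $k(D)$. Adapted systems exist for every $D$, because $X$ and $D$ are both smooth at a
general point of $D$.

Given finitely many prime divisors, there is a system $x$ such that $\Gamma_x$ contains none
of them. To find it, choose a system adapted to each of these divisors. By the approximation
theorem for valuations, there is an $x$ that agrees with each chosen system modulo the
square of the corresponding maximal ideal.

\section{Linear systems of big divisors}

\parag For a reflexive sheaf $\cF$ and a divisor $M$, we write $\cF(M)$ for the reflexive
hull of $\cF\otimes\cO_X(M)$. This section is devoted to the proof of the following
statement.

\begin{theorem}\label{main}
Let $X$ be a normal projective variety of dimension $n\ge2$ over an algebraically closed
field, and let $L$ be a big divisor on $X$.

1) For every divisor $G$ the limit
$$
\lambda_L(G)=\lim_{m\to\infty}\frac{h^0(mL+G)-h^0(mL)}{m^{n-1}}
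$$
exists, and $\lambda_L$ is a homomorphism from $\Cl(X)$ to $\mathbb R$. For a good prime
divisor $D$ one has $\lambda_L(D)=\vol_{X|D}(L)/(n-1)!$.

2) For every reflexive sheaf $\cF$ of rank $r$,
$$
h^0(\cF(mL))=r\,\frac{\vol(L)}{n!}\,m^n+
\Bigl(\lambda_L(c_1(\cF))-\frac r2\,\lambda_L(K_X)\Bigr)m^{n-1}+O(m^{n-2}).
$$
\end{theorem}

If $X$ is smooth over $\mathbb C$, then $\vol_{X|D}(L)=\langle L^{n-1}\rangle\cdot D$ for
every prime divisor $D$ by \cite[Theorem B]{BFJ}. Good prime divisors generate $\Cl(X)$, so
in this case $(n-1)!\,\lambda_L(G)=\langle L^{n-1}\rangle\cdot G$ for all $G$. This gives
formula \eqref{smooth}.

\parag In the next three lemmas $k$ has characteristic $p>0$, and $q=p^e$ with $e\ge1$. Let
$x$ be a coordinate system. The $q^n$ monomials $x^a$ with $a\in\{0,\dots,q-1\}^n$ form a
basis of $\KK$ over the subfield $\KK^q$ of $q$-th powers. Thus
$$
\theta_x:\KK^{\oplus q^n}\longrightarrow\KK,\qquad (f_a)\longmapsto\sum_af_a^q\,x^a,
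$$
is an additive bijection, and $\theta_x(gv)=g^q\theta_x(v)$ for $g\in\KK$. Put
$$
(V_{x,q})_D=\theta_x^{-1}(\cO_{X,D}).
$$
This is the direct image of $\cO_X$ under the $e$-th power of Frobenius, written in the
basis $x^a$.

\begin{lemma}\label{sandwich}
One has $\cO(-\Gamma_x)^{q^n}\subset V_{x,q}\subset\cO(\Gamma_x)^{q^n}$. In particular,
$V_{x,q}$ is a lattice. For every divisor $M$, the map $\theta_x$ takes $H^0(V_{x,q}(M))$
onto $H^0(qM)$, and these spaces have the same dimension.
\end{lemma}

\begin{proof}
The first inclusion holds because $\dv(x^a)\ge-qQ_x$.

For the second we use the $e$-th iterate $C$ of the Cartier operator on rational $n$-forms
(see \cite[\S1.3]{BK}). It is additive, satisfies $C(g^q\omega)=gC(\omega)$, and preserves
regularity at smooth points of $X$. Moreover $C(x_1^{q-1}\cdots x_n^{q-1}dx)=dx$, and
$C(x^bdx)=0$ unless all $b_i\equiv-1\pmod q$.

Let $f=\sum f_a^qx^a\in\cO_{X,D}$. Fix $a$ and put $a'_i=q-1-a_i$. Then
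$f_a\,dx=C(fx^{a'}dx)$. Write $\kappa=\ord_DK_x$ and $j=\ord_DQ_x+\max(0,-\kappa)$. The form
$fx^{a'}dx$ has order at least $-qj$ along $D$, so $f_a\,dx$ has order at least $-j$. Hence
$$
\ord_Df_a\ge-j-\kappa=-\ord_DQ_x-\max(0,\kappa)\ge-\ord_D\Gamma_x .
$$

The last assertion follows from the definition of $V_{x,q}$, since $k$ is perfect.
\end{proof}

The next formula is well known on the level of divisor classes (cf.\ \cite{Ku}). We need it
as an equality of divisors.

\begin{lemma}\label{chern}
$c_1(V_{x,q})=\frac12\,q^{n-1}(q-1)\,K_x$.
\end{lemma}

\begin{proof}
Let $D$ be a prime divisor and $y$ a system adapted to it. By Lemma \ref{sandwich}, applied
to $y$, the monomials $y^b$ form a basis of $\cO_{X,D}$ over its subring of $q$-th powers. So
the vectors $\theta_x^{-1}(y^b)$ form a basis of $(V_{x,q})_D$. If
$x^a=\sum_bg_{ab}\,y^b$ with $g_{ab}\in\KK^q$, it follows that
$$
q\ord_Dc_1(V_{x,q})=\ord_D\det(g_{ab}).
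$$
Put $J=dx/dy$. Since $\ord_DJ=\ord_DK_x$, it suffices to show that
$\det(g_{ab})=J^{q^n(q-1)/2}$.

Consider $R=\KK\otimes_{\KK^q}\KK$ as a $\KK$-algebra through the first factor, and let
$I\subset R$ be the ideal of the diagonal. Put $\xi_i=1\otimes x_i-x_i\otimes1$ and
$\eta_i=1\otimes y_i-y_i\otimes1$. Then
$$
R=\KK[\xi]/(\xi_1^q,\dots,\xi_n^q)=\KK[\eta]/(\eta_1^q,\dots,\eta_n^q).
$$
The bases $1\otimes x^a$ and $\xi^a$ of $R$ differ by a unitriangular matrix, and so do the
bases $1\otimes y^b$ and $\eta^b$. Hence $\det(g_{ab})$ is the determinant of the transition
from $\eta^b$ to $\xi^a$.

Now $\xi_i\equiv\sum_j(\partial x_i/\partial y_j)\eta_j$ modulo $I^2$. Passing to the graded
ring of the $I$-adic filtration, we see that $\det(g_{ab})$ is the determinant of the action
of the Jacobian matrix on $\KK[\eta]/(\eta_1^q,\dots,\eta_n^q)$. The determinant of this
representation of $GL_n$ is a character $\det^N$. Evaluating it on scalar matrices gives
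$nN=\sum_b|b|=nq^n(q-1)/2$.
\end{proof}

\begin{lemma}\label{restricted}
Let $y$ be adapted to $D$, and let $P\ge\Gamma_y$ be a divisor that does not contain $D$.
Then for every divisor $M$
$$
q^{n-1}w_D(M-P)\le w_D(qM)\le q^{n-1}w_D(M+P).
$$
\end{lemma}

\begin{proof}
We may assume that $\ord_DM=0$. By Lemma \ref{sandwich},
$$
\theta_y\bigl(H^0(M-P)^{\oplus q^n}\bigr)\subset H^0(qM)\subset
\theta_y\bigl(H^0(M+P)^{\oplus q^n}\bigr).
$$
All functions in $H^0(M\pm P)$ are regular along $D$, and
$$
\Bigl(\sum_bf_b^q\,y^b\Bigr)\Big|_D=\sum_{b_n=0}(f_b|_D)^q\,(y|_D)^b .
$$
The $q^{n-1}$ monomials on the right are linearly independent over $k(D)^q$. So the images
in $k(D)$ of the two outer spaces have dimensions $q^{n-1}w_D(M-P)$ and $q^{n-1}w_D(M+P)$.
\end{proof}

\parag Let the characteristic be arbitrary again. We single out a finite amount of data that
determines all the constants in the proof.

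\begin{definition}\label{frame}
A {\sf frame} for a divisor $L$ consists of

a) a coordinate system $x$ and a divisor $\Gamma\ge\Gamma_x$, with set of components
$\Sigma$;

b) for each $D\in\Sigma$, a system $y_D$ adapted to $D$ and a divisor $P_D\ge\Gamma_{y_D}$
that does not contain $D$;

c) an integer $c\ge1$ such that $0\le_D(c+1)L$ and $0\le_DcL\pm G$ for all $D\in\Sigma$ and
$G\in\cG_D$.
\end{definition}

Given a frame, put
$$
b=\max_{D\in\Sigma}w_D((c+1)L),\qquad
\varepsilon(m)=b\bigl((m+2c)^{n-1}-m^{n-1}\bigr).
$$
Thus $\varepsilon(m)=O(m^{n-2})$. The set $\Sigma$ is not empty, since the $x_i$ have poles.
Condition c) with $G=0$ implies that $0\le_DmL$ for $m\gg0$. So the limits $\alpha$ and
$\nu_D$ in \eqref{limits} exist for $D\in\Sigma$.

\begin{proposition}\label{estimates}
Suppose that a frame for $L$ is given. Then $0\le\nu_D\le b$ for $D\in\Sigma$, and for all
$m>2c$
\begin{equation}\label{first}
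|w_D(mL+G)-\nu_Dm^{n-1}|\le\varepsilon(m)\qquad(D\in\Sigma,\ G\in\cG_D),
\end{equation}
\begin{equation}\label{second}
\Bigl|\,h^0(mL)-\alpha m^n+\frac{m^{n-1}}2\sum_{D\in\Sigma}\nu_D\ord_DK_x\Bigr|
\le3\gamma\,\varepsilon(m).
\end{equation}
\end{proposition}

\begin{proof}
{\it Case 1: $k$ has characteristic $p>0$.} By c) and \eqref{mono}, for $G\in\cG_D$ and all
$m$ we have
\begin{equation}\label{squeeze}
w_D((m-c)L)\le w_D(mL\pm G)\le w_D((m+c)L).
\end{equation}
We take $G=-P_D$ and apply Lemma \ref{restricted}. This gives
$$
q^{n-1}w_D((m-c)L)\le w_D(qmL)\le q^{n-1}w_D((m+c)L).
$$
Divide by $q^{n-1}$ and let $q\to\infty$. For all $m\ge1$ we get
$$
w_D((m-c)L)\le\nu_Dm^{n-1}\le w_D((m+c)L).
$$
The case $m=1$ shows that $\nu_D\le b$. Combining these inequalities with \eqref{squeeze},
we find for $m>2c$
$$
\nu_D(m-2c)^{n-1}\le w_D(mL+G)\le\nu_D(m+2c)^{n-1}.
$$
Since $t\mapsto t^{n-1}$ is convex for $t\ge0$, this implies \eqref{first}.

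The lattice $V_{x,q}$ is bounded by $(\Gamma,P)$ for every $q$. Indeed, condition a) follows
from Lemma \ref{sandwich}. For $D\in\Sigma$, the monomials in $y_D$ with exponents less than
$q$ lie in $H^0(qP_D)$. Their preimages under $\theta_x$ therefore lie in
$H^0(V_{x,q}(P_D))$, and they generate $(V_{x,q})_D$. This is condition b).

By \eqref{first}, we can apply Proposition \ref{compare} with $M=mL$, $u_D=\nu_Dm^{n-1}$ and
$r=q^n$. In view of Lemmas \ref{sandwich} and \ref{chern}, it gives
$$
\Bigl|\,h^0(qmL)-q^nh^0(mL)-\frac{q^{n-1}(q-1)}2\,m^{n-1}\sum_{D\in\Sigma}\nu_D\ord_DK_x\Bigr|
\le3q^n\gamma\,\varepsilon(m).
$$
Dividing by $q^n$ and letting $q\to\infty$, we obtain \eqref{second}.

\smallskip
\noindent{\it Case 2: $k$ has characteristic $0$.} Each of the finitely many relations in c)
is witnessed by a rational function. Once these functions are chosen, all conditions in
Definition \ref{frame} become conditions on the coefficients of the divisors of finitely many
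functions and forms.

Fix $N>2c$. By Proposition A of the Appendix, there is a normal projective variety $X_N$ of
dimension $n$ in positive characteristic, with a divisor and a frame for it, such that

\smallskip
-- the set $\Sigma$, the sets $\cG_D$, and the integers $c$, $\gamma$, $\ord_DK_x$ are the same
as for $X$;

-- the numbers $h^0(mL+G)$ and $h^0(mL+G-D)$ are the same as for $X$ whenever $1\le m\le N$,
$D\in\Sigma$ and $G\in\cG_D$.

\smallskip
\noindent In particular, $b$ and the function $\varepsilon$ are the same as well. Let
$\alpha^{(N)}$ and $\nu_D^{(N)}$ be the limits \eqref{limits} for $X_N$. By Case 1,
inequalities \eqref{first} and \eqref{second} hold on $X$ for $2c<m\le N$, with
$\alpha^{(N)}$ and $\nu_D^{(N)}$ in place of $\alpha$ and $\nu_D$.

We have $0\le\nu_D^{(N)}\le b$. Inequality \eqref{second} for $m=2c+1$ then shows that the
sequence $\alpha^{(N)}$ is bounded too. Choose a subsequence along which all these numbers
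converge. Their limits satisfy \eqref{first} and \eqref{second} for every $m>2c$. Letting
$m\to\infty$, we see that these limits are $\alpha$ and $\nu_D$.
\end{proof}

\parag {\bf Proof of Theorem \ref{main}.} Let $\cF$ be reflexive of rank $r$. The
intersection of the local rings of the components of $B$ is a semilocal principal ideal
domain. So we can choose a basis of the generic fibre of $\cF$ that is a basis at the generic
point of every component of $B$. Then $\cF$ becomes a lattice $V$ that differs from $\cO^r$
only along good prime divisors.

By \ref{coordinates}, there is a coordinate system $x$ for which all components of $\Gamma_x$
are good. Choose $\Gamma\ge\Gamma_x$ with good components such that
$\cO(-\Gamma)^r\subset V\subset\cO(\Gamma)^r$. For each $D\in\Sigma$ choose an adapted system
$y_D$, and put $P_D=\Gamma_{y_D}+H_D$. Here $H_D$ is an effective ample Cartier divisor that
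does not contain $D$ and for which $\cF(H_D)$ is globally generated. Then $V$ is bounded by
$(\Gamma,P)$. By Lemma \ref{good}, any sufficiently large $c$ completes these data to a frame
for $L$.

Inequality \eqref{first} and Proposition \ref{compare} now give
\begin{equation}\label{sheaf}
h^0(\cF(mL))=r\,h^0(mL)+m^{n-1}\sum_{D\in\Sigma}\nu_D\ord_Dc_1(V)+O(m^{n-2}).
\end{equation}
In particular, take $V=\cO(G)$, where all components of $G$ are good. We find that
$\lambda_L(G)$ exists and equals $\sum_D\nu_D\ord_DG$. Every divisor is linearly equivalent to
such a $G$, and the definition of $\lambda_L(G)$ depends only on the class of $G$. This
proves 1).

The sum in \eqref{sheaf} is therefore $\lambda_L(c_1(\cF))$, and the sum in \eqref{second} is
$\lambda_L(K_X)$. Substituting \eqref{second} into \eqref{sheaf} proves 2). \qed

\begin{remark}\label{sharp}
There is no third coefficient in general. Let $C$ be a complex elliptic curve, $\mathcal T$ a
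line bundle of order $2$ on $C$, and $\mathcal A$ a line bundle of degree $1$. On the surface
$S=\mathbb P(\mathcal T\oplus\mathcal A)$ the tautological divisor $L_0$ is big, and
$$
h^0(mL_0)=\sum_{j=0}^mh^0(\mathcal T^{m-j}\otimes\mathcal A^j)
=\frac{m(m+1)}2+\frac{1+(-1)^m}2 .
$$
On $S\times\mathbb P^{n-2}$, let $L$ be the sum of the pull-backs of $L_0$ and a hyperplane.
Then $h^0(mL)=h^0(mL_0)\binom{m+n-2}{n-2}$, and the error in Theorem \ref{main}, divided by
$m^{n-2}$, has two distinct limit points.

Bigness cannot be dropped either. For $\mathcal T\boxtimes\cO(1)$ on $C\times\mathbb P^{n-1}$,
already the coefficient of $m^{n-1}$ depends on the parity of $m$.
\end{remark}

\section{Hilbert functions of divisorial valuations}

\parag Let $z\in X$ be a closed point, and let $\pi:Y\to X$ be a birational morphism with $Y$
normal and projective. Let $E$ be a nonzero effective divisor on $Y$ all of whose components
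are mapped to $z$. Consider the ideals $\mathfrak a_m=\pi_*\cO_Y(-mE)$ and their colengths
$$
\ell_E(m)=\dim_k\cO_{X,z}/\mathfrak a_m .
$$
The algebra $\bigoplus\mathfrak a_m$ need not be finitely generated. The function $\ell_E$ was
described for surfaces in \cite{CS}, and its leading term in any dimension is studied in
\cite{ELS}, \cite{LM}, \cite{Cu}. If $E$ is prime and $K_X$ is $\mathbb Q$-Cartier, we write
$$
A_X(E)=1+\ord_E(K_Y-\pi^*K_X)
$$
for the log discrepancy.

\begin{theorem}\label{local}
There are real numbers $v$ and $\beta$ such that
$$
\ell_E(m)=\frac{v}{n!}\,m^n+\beta m^{n-1}+O(m^{n-2}).
$$
If $E$ is prime and $K_X$ is $\mathbb Q$-Cartier, then
$$
\ell_E(m)=v\left(\frac{m^n}{n!}+\frac{A_X(E)-1}{2}\cdot\frac{m^{n-1}}{(n-1)!}\right)+O(m^{n-2}).
$$
\end{theorem}

\begin{proof}
Let $e$ be the largest coefficient of $E$, so that $\mathfrak m_z^{em}\subset\mathfrak a_m$. Take
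a very ample divisor $H_0$ on $X$ and put $H=aH_0$, where $a>e$ is so large that
$L=\pi^*H-E$ is big. Sections of $emH_0$ generate $\cO_{X,z}/\mathfrak m_z^{em}$. For a fixed
Cartier divisor $G$ on $X$, the divisor $(a-e)mH_0+G$ is base point free for $m\gg0$. Hence, for
$m\gg0$ and $0\le j\le m$,
\begin{equation}\label{colength}
h^0\bigl(Y,\pi^*(mH+G)-jE\bigr)=h^0(X,mH+G)-\ell_E(j).
\end{equation}
Take $G=0$ and $j=m$, and apply Theorem \ref{main} to $(X,H)$ and to $(Y,L)$. We obtain the
first formula, with
$$
2\beta=\lambda_L(K_Y)-\lambda_H(K_X).
$$

Now let $E$ be prime and $K_X$ be $\mathbb Q$-Cartier. Extend $\lambda_L$ and $\lambda_H$ linearly
to $\mathbb Q$-divisors. Formula \eqref{colength} with $j=m$ gives
$\lambda_L(\pi^*G)=\lambda_H(G)$, and hence $\lambda_L(\pi^*K_X)=\lambda_H(K_X)$. With $G=0$ and
$j=m-1$ it gives
$$
\lambda_L(E)=\lim_{m\to\infty}\frac{\ell_E(m)-\ell_E(m-1)}{m^{n-1}}=\frac v{(n-1)!},
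$$
where the second equality uses the first formula. If $E'\ne E$ is an exceptional prime divisor,
then $H^0(mL+E')=H^0(mL)$ because $X$ is normal. So $\lambda_L(E')=0$. Since
$$
K_Y=\pi^*K_X+(A_X(E)-1)E+\sum_{E'\ne E}a_{E'}E',
$$
we conclude that $2\beta=(A_X(E)-1)\,v/(n-1)!$.
\end{proof}

\parag Finally, let $X$ be a smooth Fano variety, $\pi:Y\to X$ a birational morphism with $Y$
smooth and projective, and $E$ an arbitrary prime divisor on $Y$. Put $L=-\pi^*K_X$. The mean
order of vanishing of $|-mK_X|$ along $E$ is
$$
S_m(E)=\frac1{m\,h^0(mL)}\sum_{j\ge1}h^0(mL-jE).
$$
Its limit $S(E)$ enters the valuative criterion for K-stability through the difference
$A_X(E)-S(E)$. When the algebra $\bigoplus_{m,j\ge0}H^0(mL-jE)$ is finitely generated, K.~Fujita
\cite{FK} identified this difference, up to a positive factor, with a Donaldson--Futaki
invariant, which is read off from the coefficient of $1/m$ in $S_m(E)$. We can remove the
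hypothesis.

\begin{theorem}
For every $E$ as above,
$$
S_m(E)=S(E)-\frac{A_X(E)-S(E)}{2m}+O(m^{-2}).
$$
\end{theorem}

\begin{proof}
Put $T(m)=\sum_{j\ge0}h^0(mL-jE)$ and $\alpha=(-K_X)^n/n!$. Choose an integer $\tau>0$ such that
$H^0(mL-jE)=0$ whenever $m\ge1$ and $2j\ge\tau m$. Let $Z=\mathbb P(\cO_Y\oplus\cO_Y(-E))$, with
tautological divisor $\xi$. We denote divisors on $Y$ and their pull-backs to $Z$ by the same
letters. Since $L$ is big on $Y$, and $\xi$ is effective and relatively ample, the divisor
$M=L+\tau\xi$ is big on $Z$. We have $h^0(Z,mM)=T(m)$. By Theorem \ref{main},
$$
T(m)=\alpha S(E)\,m^{n+1}-\tfrac12\lambda_M(K_Z)\,m^n+O(m^{n-1}).
$$

The canonical class of $Z$ is
$$
K_Z=-2\xi-E+K_Y=-2\xi-L+(A_X(E)-2)E+\sum_{E'\ne E}a_{E'}E',
$$
where the $E'$ are $\pi$-exceptional. By the choice of $\tau$,
$$
h^0(mM+\xi)=h^0(mM+E')=T(m),
$$
$$
h^0(mM+L)=T(m+1),\qquad h^0(mM+E)=T(m)+h^0(mL+E).
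$$
Hence $\lambda_M(\xi)=\lambda_M(E')=0$, $\lambda_M(L)=(n+1)\alpha S(E)$ and $\lambda_M(E)=\alpha$. It
follows that
$$
T(m)-h^0(mL)=\alpha\Bigl(S(E)\,m^{n+1}+\frac{(n+1)S(E)-A_X(E)}2\,m^n\Bigr)+O(m^{n-1}).
$$
It remains to divide by $m\,h^0(mL)=\alpha\bigl(m^{n+1}+\frac n2m^n\bigr)+O(m^{n-1})$.
\end{proof}

\section*{Appendix}

We record the form of reduction to positive characteristic that was used in Proposition
\ref{estimates}. The argument is standard.

Let $k$ have characteristic $0$, and let $D_1,\dots,D_t$ be distinct prime divisors on $X$.
Suppose we are given finitely many nonzero rational functions $f$, finitely many coordinate
systems $x$ made of these functions, and finitely many divisors $M$. Assume that all the divisors
$\dv f$, $K_x$ and $M$ are combinations of the $D_i$.

\begin{propA}
There exist an algebraically closed field $k'$ of positive characteristic, a normal projective
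variety $X'$ of dimension $n$ over $k'$, distinct prime divisors $D'_1,\dots,D'_t$ on $X'$, and a
nonzero rational function $f'$ on $X'$ for each given $f$, with the following properties. Write
$(\sum a_iD_i)'=\sum a_iD'_i$. Then:

1) $\dv f'=(\dv f)'$ for each given $f$;

2) for each given $x$, the tuple $x'$ is a coordinate system and $K_{x'}=(K_x)'$;

3) $h^0(X',M')=h^0(X,M)$ for each given $M$.
\end{propA}

\begin{proof}
All the data descend to a projective scheme $\mathcal X$ over $S=\Spec R$, where $R\subset k$ is a
finitely generated ring. Let $\mathcal D_i\subset\mathcal X$ be the models of the $D_i$. We replace
$S$ by a dense open subset several times.

By generic flatness and the constructibility theorems of \cite[\S\S9.7, 9.9]{EGA}, we may assume
the following. The base $S$ is regular. The scheme $\mathcal X$ is flat over $S$, with
geometrically normal and integral fibres of dimension $n$. The $\mathcal D_i$ are flat over $S$,
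with geometrically integral and pairwise distinct fibres of dimension $n-1$.

The smooth locus $\mathcal U$ of $\mathcal X\to S$ is regular, and its complement has codimension at
least $2$ in each fibre. On $\mathcal U$, consider the divisors of the functions $f$ and of the
rational sections $dx$ of $\Omega^n_{\mathcal U/S}$. After shrinking $S$ they have no vertical
components, so they are combinations of the $\mathcal D_i$ with the original coefficients.
Restricting these Cartier divisors, we get 1) and 2) on every geometric fibre.

For $M=\sum a_iD_i$, consider the coherent sheaf $\cO_{\mathcal X}(\sum a_i\mathcal D_i)$. After
shrinking $S$, it is flat over $S$, and its geometric fibres are torsion free and satisfy $S_2$
\cite[\S9.9]{EGA}. These fibres agree with the sheaves $\cO(M')$ on the smooth locus, and hence
everywhere. After one more shrinking, its direct image on $S$ is locally free and commutes with
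base change. This gives 3) on every geometric fibre.

The residue field of a closed point of $S$ is finite. We take for $X'$ the geometric fibre over
such a point.
\end{proof}

\end{document}
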